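\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\invp}[1]{[#1]_{\pm}}
\newcommand{\oH}{\overline H}
\newcommand{\oM}{\overline M}

\title{The Babai--Godsil conjecture holds down to logarithmic valency}
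\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that $O(\log n)$ random elements of a group of order $n$ give, with high
probability, a graphical regular representation, unless the group is abelian of exponent
greater than two or generalized dicyclic. The Babai--Godsil conjecture, proved by Xia and
Zheng, is the corresponding statement at valency about $n/2$. More generally, for every
finite group and every density $p$ with $k=\min\{p,1-p\}\,n\ge C\log n$, a random Cayley
graph has only the unavoidable inverse-pair symmetries with probability at least
$1-e^{-ck}$, and it keeps this property under every change of at most $ck$ elements of the
connection set. The threshold, the exponent and the number of changes are optimal up to
the absolute constants. The same threshold holds for digraphical regular representations
of all finite groups. The proof shows that an extra automorphism forces many coincidences
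among the generators, in a pattern drawn from a short list that is fixed in advance.
\end{abstract}
{\small\noindent\textbf{2020 Mathematics Subject Classification.} Primary 05C25; Secondary 05C80, 20B25, 20P05.\par
\noindent\textbf{Keywords.} Random Cayley graph; graphical regular representation; Babai--Godsil conjecture; threshold; expander.\par}

\section{The Babai--Godsil conjecture and sparse Cayley graphs}

Let $G$ be a group. A \emph{connection set} is a set $S=S^{-1}\subseteq G\setminus\{1\}$, and
$\Cay(G,S)$ joins $x$ to $y$ when $xy^{-1}\in S$. This graph is a \emph{graphical regular
representation} (GRR) if its only automorphisms are the right translations. Watkins's
conjecture asserts that GRRs exist, apart from two infinite families and finitely many small
groups. Babai and Godsil conjectured that for finite groups they are typical, and Xia and
Zheng proved this \cite{XZ}. That theorem concerns uniformly random connection sets, which
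contain about half of the group. We show that logarithmically many elements suffice.

\begin{maintheorem}[Logarithmically many random generators]\label{thm:A}
There are absolute constants $C,c>0$ with the following property. Let $G$ be a group of order
$n\ge2$ that is neither abelian of exponent greater than two nor generalized dicyclic, and let
$C\log n\le k\le n/2$. If $s_1,\dots,s_k$ are independent uniform elements of $G$, then
$\Cay(G,\{s_1^{\pm1},\dots,s_k^{\pm1}\}\setminus\{1\})$ is a GRR with probability at least
$1-e^{-ck}$.
\end{maintheorem}

The order $\log n$ cannot be lowered for all groups, since fewer than $\log_2n$ elements do not
generate an elementary abelian $2$-group of order $n$.

The two excluded families have symmetries that no connection set removes. Following
\cite{Sut}, put $\invp g=\{g,g^{-1}\}$ and
\[
\Xi(G)=\{x\in\Sym(G): x(w)x(v)^{-1}\in\invp{wv^{-1}}\text{ for all }v,w\in G\}.
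\]
This group acts on every Cayley graph of $G$. We say that $S$ \emph{realizes} $\Xi(G)$ if
$\Aut(\Cay(G,S))=\Xi(G)$. Outside the two families, $\Xi(G)$ is the group $R(G)$ of right
translations, so a realizing set gives a GRR. A \emph{$p$-random} connection set contains each
nonidentity inverse pair independently with probability $p$.

\begin{maintheorem}[All groups, all densities, and arbitrary edits]\label{thm:B}
There are absolute constants $C,c>0$ with the following property. Let $G$ be any group of order
$n\ge2$, let $S$ be $p$-random, and suppose that $k=\min\{p,1-p\}\,n\ge C\log n$. With
probability at least $1-e^{-ck}$,
\[
\Aut(\Cay(G,T))=\Xi(G)\quad\text{for every connection set $T$ with }|S\mathbin\triangle T|\le ck.
\]
\end{maintheorem}

For every group, both occurrences of $ck$ are optimal up to the value of $c$. Indeed, for
$p\le1/2$ the set $S$ is empty with probability at least $e^{-2k}$, and usually it can be
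emptied by $2k$ deletions.

For digraphs no group is excluded. A \emph{digraphical regular representation} (DRR) is a
Cayley digraph whose automorphism group is $R(G)$.

\begin{maintheorem}[Sparse Cayley digraphs]\label{thm:C}
There are absolute constants $C,c>0$ with the following property. Let $G$ be any group of order
$n\ge2$, and put each nonidentity element into $S$ independently with probability $q$. If
$k=\min\{q,1-q\}\,n\ge C\log n$, then the Cayley digraph of $S$ is a DRR with probability at
least $1-e^{-ck}$.
\end{maintheorem}

All three statements follow from Theorem~\ref{thm:weighted}. Section~\ref{sec:cons} derives
sparse realizing sets with prescribed elements and shows that a sparse random Cayley graph
usually determines its group.

\subsection{Idea of the proof}

Give the ordered pair $(v,w)$ the \emph{label} $wv^{-1}$. A group $H$ of automorphisms that
contains $R(G)$ and is not contained in $\Xi(G)$ changes some label to something other than its
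inverse. We first show that it does so for a fixed proportion of the generators. This is proved
for all $H$ at once, by operator concentration on $G\times G$ (Lemma~\ref{lem:spectral}).

Each such generator is tied to another generator. If the ties follow a pattern chosen before $S$
is drawn, and the pattern is read on a coset space of size $u>k^{3/2}$, then they have
probability $u^{-\Omega(k)}$ (Lemma~\ref{lem:witness}). We can therefore afford $u^{O(\log n)}$
patterns, and the rest of the proof finds a list of about that size.

Take $H$ minimal, and let $N$ be its largest normal subgroup inside $\Xi(G)$. Suppose first that
$N$ has at most $k^{3/2}$ orbits. Every label then occurs inside a union of $k^{4/5}$ of these
orbits, and the restriction of an automorphism to that union has a short description. This gives
the required list (Proposition~\ref{prop:few}).

Otherwise we pass to $H/N$ and take a minimal normal subgroup $\oM$. It has at most $k^{3/2}$
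orbits, since double cosets would otherwise supply a pattern. If $\oM$ is abelian, a theorem on
Sylow intersections shows that the quotient graph has at most $k^{9/2}$ vertices, and the
restriction argument applies again. If $\oM$ is nonabelian, we use expansion to bound its order.
A large vertex stabilizer would contain many commuting perfect subgroups, or many $3$-cycles, or
a composition factor too large for the valency. In the first two cases adjacent vertices would
share almost all of these objects, which is impossible in an expander. Once $|\oM|$ is bounded,
the possible actions of $H/N$ can be counted.

\subsection{Conventions, notation, and dependencies}\label{sec:conv}

Groups are finite unless stated otherwise, and logarithms without a subscript are natural.
Implied constants are absolute. For $L\le G$, the set of right cosets $Lg$ is $L\backslash G$.
Right translations preserve labels. If $R(G)\le H\le\Sym(G)$ and $M\trianglelefteq H$, the orbits
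of $M$ form a partition invariant under $R(G)$. They are therefore the right cosets of a subgroup
of $G$, namely the orbit $M(1)$. A group of order $h$ is generated by at most $\log_2h$ elements,
so it has at most $h^{O(\log h)}$ subgroups and automorphisms.

\paragraph{Dependencies and scope.}
We use the following published results.
\begin{enumerate}[label=(I\arabic*),leftmargin=*]
\item\label{I:LdS} (Leemann--de la Salle \cite[Theorems 2 and 8]{LdS}; see also \cite{BDS}.)
We have $|\Xi(G)|\le8|G|$, and $\Xi(G)=R(G)$ unless $G$ is abelian of exponent greater than two
or generalized dicyclic. If $\Sigma$ is a symmetric generating set of $G$, and $x\in\Sym(G)$
satisfies $x(gv)\in\invp g\,x(v)$ for all $v\in G$ and $g\in\Sigma\cup\Sigma^2\cup\Sigma^3$, then
$x\in\Xi(G)$.
\item\label{I:Tropp} (Matrix Bernstein inequality \cite[Theorem 1.4]{Tropp}.) Let $Z_i$ be
independent symmetric $d\times d$ matrices with mean zero, with $\|Z_i\|\le r$ and
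$\|\sum\mathbb EZ_i^2\|\le\sigma^2$. Then $\|\sum Z_i\|\ge y$ has probability at most
$2d\exp(-y^2/(2\sigma^2+2ry/3))$.
\item\label{I:LPS} (Liebeck--Pyber--Shalev \cite{LPS}.) A group of order $h$ has $O(h^{3/2})$
maximal subgroups. Descending along maximal chains, it has at most
$h^{O(\log u)}=u^{O(\log h)}$ subgroups of index $u$.
\item\label{I:Zenkov} (Zenkov \cite{Zen}.) For every prime $q$, a finite group $Q$ has three
Sylow $q$-subgroups, not necessarily distinct, whose intersection is $O_q(Q)$.
\item\label{I:Collins} (Collins \cite[Theorem A]{Col}.) Let $J$ be a finite linear group of degree
$d\ge71$ in characteristic $r>0$, with $O_r(J)=1$. Let $E$ be the product of its components of
Lie type in characteristic $r$. Then $|J:AE|\le d^{O(d)}$ for some abelian normal subgroup $A$.
\item\label{I:DM} (\cite[Theorem 5.2A]{DM}.) For large $a$, a subgroup of $\Alt(a)$ of index less
than $\binom a{13}$ contains the pointwise stabilizer of at most $12$ points.
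\item\label{I:simple} (The classification, with \cite[Chapter 5]{KL}.) There are $O(h)$ nonabelian
simple groups $\Lambda$ of order at most $h$, and each has $|\Aut\Lambda|\le|\Lambda|^2$. A simple
group of Lie type of rank $r$ over $\F_q$ has order $q^{O(r^2)}$, and each of its proper subgroups
has index $q^{\Omega(r)}$.
\end{enumerate}
Inputs \ref{I:LPS}--\ref{I:Collins} and \ref{I:simple} depend on the classification of finite
simple groups. None of them is needed when $k\ge n^{2/3}$; see Remark~\ref{rem:dense}.

\subsection{The weighted theorem and the three deductions}

\begin{theorem}[Weighted form]\label{thm:weighted}
There are absolute constants $C,c>0$ with the following property. Let $|G|=n\ge2$, let
$p\le3/4$, and suppose that $k=pn\ge C\log n$. Form $S$ by selecting the nonidentity inverse pairs
independently, each with a probability in $[p/2,p]$. With probability at least $1-e^{-ck}$, every
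connection set $T$ with $|S\mathbin\triangle T|\le10^{-7}k$ generates $G$ and realizes $\Xi(G)$.
\end{theorem}

\begin{proof}[Deduction of Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C}]
Theorem~\ref{thm:B} is immediate for $p\le1/2$, and follows by complementation for $p>1/2$.

For Theorem~\ref{thm:A}, draw a Poisson number of elements with mean $k$. Inverse pairs are then
selected independently. The probability is $p=1-e^{-2k/n}$ for a pair of size two, and
$1-e^{-k/n}\ge p/2$ for an involution. Here $k/n\le p\le3/4$. Conditioning on exactly $k$ draws
multiplies the failure probability by $O(\sqrt k)$, which is absorbed by decreasing $c$. Finally
$\Xi(G)=R(G)$ by \ref{I:LdS}.

For Theorem~\ref{thm:C} we may assume $q\le1/2$. Let $S^\circ$ be the union of the inverse pairs
that meet $S$ in exactly one element. Theorem~\ref{thm:weighted} applies to $S\cup S^{-1}$ with
$p=2q-q^2$, and to $S^\circ$ with $p=2q(1-q)$. So, with the required probability, every
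automorphism $x$ of the digraph lies in $\Xi(G)$, and $S\cap S^\circ$ generates $G$. For
$s\in S\cap S^\circ$ and $v\in G$ we have $x(sv)x(v)^{-1}\in\invp s\cap S=\{s\}$. Hence
$x(g)=gx(1)$ for all $g$.
\end{proof}

\subsection{The historical formulation and the scope of the result}

The existence problem for finite GRRs was completed by Godsil \cite{God}. Babai and Godsil
\cite{BG} proved their conjecture for nonabelian nilpotent groups of odd order. Morris and Spiga
\cite{MS} proved the directed version for all groups, and Xia and Zheng \cite{XZ} proved the
undirected version. The abelian and generalized dicyclic analogues are in \cite{DSV,MSV}. These
results concern the uniform measure, which is the case $p=1/2$ of Theorems~\ref{thm:B}
and~\ref{thm:C}. We know of no earlier theorem that covers all groups at a density tending to
zero. Sparse GRRs were known through explicit constructions \cite{LdSJAC}, and through random
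generation for families of simple groups \cite{XZZ}.

Our starting point is Sutherland's proof of Watkins's conjecture for infinite groups \cite{Sut}.
It constructs large families of realizing sets with prescribed finite data. It makes no claim
that realizing sets are typical, and its stability theorem preserves an auxiliary hierarchy
rather than the automorphism group. For many countably infinite groups they are not typical,
because a $\frac12$-random Cayley graph is almost surely the Rado graph \cite{CJ}.
Theorem~\ref{thm:B} gives typicality and stability of the automorphism group for all finite
groups. We do not determine the best constant $C$, or the threshold of an individual group.

\subsection{Related results on random graphs and groups}

Erd\H os and R\'enyi \cite{ER} showed that almost all graphs are far from having a symmetry.
Wright \cite{Wri} found the threshold for asymmetry, and Kim, Sudakov and Vu \cite{KSV} proved
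sparse versions that allow edits. Theorem~\ref{thm:B} is an analogue for Cayley graphs. Its range
is that of the Alon--Roichman expansion theorem \cite{AR}. Cutoff \cite{Zhu} and diameter
thresholds \cite{CMS} for random Cayley graphs of general groups have been studied recently, and
Su and Xia \cite{SX} have proved that almost all vertex-transitive graphs are Cayley graphs.

Several ingredients have precedents. Passing to a minimal overgroup and dividing by a core is the
strategy of \cite{MS,XZ}. The use of operator concentration follows Landau and Russell \cite{LR}.
Testing a permutation on the edges of an expander is in the spirit of Shpilka and Wigderson
\cite{SW}. Small sets $U$ with $UU^{-1}=G$ are classical; see \cite{KLev}.

\paragraph{Organization.}
Section~\ref{sec:labels} proves expansion and the lower bound on changed labels.
Section~\ref{sec:witness} estimates the probability of a fixed pattern and treats normal subgroups
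with few orbits. Section~\ref{sec:minimal} passes to a quotient and treats abelian minimal normal
subgroups. Section~\ref{sec:nonabelian} treats nonabelian ones and completes the proof.
Section~\ref{sec:cons} contains consequences and questions.

\section{Expansion and changes of label}\label{sec:labels}

Until the end of Section~\ref{sec:nonabelian} we keep the hypotheses of
Theorem~\ref{thm:weighted}. Write $p_g$ for the probability that $g\in S$, and put
\[
\eps=1/4000,\qquad\delta=10^{-7},\qquad\tau=k^{3/2}.
\]
The constant $C$ is chosen last. Since $n\ge k\ge C\log2$, we may assume that $k$ and $n$ exceed
any absolute constant. An event is \emph{likely} if it fails with probability $e^{-\Omega(k)}$. A
connection set $T$ is \emph{near} if $|S\mathbin\triangle T|\le\delta k$.

Let $R(G)\le H\le\Sym(G)$, and let $X$ be the stabilizer of $1$ in $H$. If $x$ is uniform in $H$,
then for every $v$ the label $x(gv)x(v)^{-1}$ is uniform in the orbit $X(g)$. Define
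\[
\kappa_H(g)=\frac{|X(g)\setminus\invp g|}{|X(g)|}.
\]
This is the probability that $x$ changes the inverse pair of the label. It is either $0$ or at
least $1/3$.

\begin{lemma}[Many labels change]\label{lem:dense}
If $H\not\le\Xi(G)$, then $\kappa_H(g)>0$ for at least $n/600$ elements $g$.
\end{lemma}

\begin{proof}
Let $F=\{g:\kappa_H(g)=0\}$, and suppose that $|G\setminus F|<n/600$. If $g\in F$, then each
$x\in H$ maps the sequence $v,gv,g^2v,\dots$ to a sequence with steps $g^{\pm1}$. Injectivity
forbids a change of direction unless $g^2=1$. So $F$ contains all powers of its elements.

Fix $g\in G$, and choose $(a,b,c,d)$ uniformly subject to $abcd=g$. Any three of these elements
are independent and uniform. There are $8+8^2+8^3=584$ words of length one, two or three in them
and their inverses. Each word either is a power of one letter, or contains some letter exactly
once and so has a uniform value. Hence for some choice all these words lie in $F$.

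Every $x\in X$ now permutes the subgroup $G_0=\langle a,b,c,d\rangle$. By \ref{I:LdS} its
restriction lies in $\Xi(G_0)$, so $x(g)\in\invp g$. Thus $F=G$, which means $H\le\Xi(G)$.
\end{proof}

\begin{lemma}[Uniform sampling of labels]\label{lem:spectral}
It is likely that every near $T$ has the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item $k/3\le|T|\le2k$.
\item If $Z\subseteq G$ has size $\theta n$, then at least $\frac25|T|\theta(1-\theta)n$ edges of
$\Cay(G,T)$ join $Z$ to its complement. In particular $T$ generates $G$.
\item $\sum_{s\in T}\kappa_H(s)\ge\eps k$ for every $H$ with $R(G)\le H\le\Sym(G)$ and
$H\not\le\Xi(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda(g)$ act on $\mathbb R^G$ by $e_v\mapsto e_{gv}$. Put
\[
\rho(g)=\lambda(g)\otimes\lambda(g)+\mathbf1_{g^2\ne1}\,\lambda(g)\otimes\lambda(g^{-1}).
\]
The sum of $\lambda$, or of $\rho$, over an inverse pair is a symmetric matrix of norm at most $4$
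and size at most $n^2$. Apply \ref{I:Tropp} with $r=4$, $\sigma^2=16k$ and $y=\delta k$. As
$k\ge C\log n$, it is likely that every near $T$ satisfies
\begin{equation}\label{eq:conc}
\Bigl\|\sum_{s\in T}\lambda(s)-\sum_{g\ne1}p_g\lambda(g)\Bigr\|\le2\delta k,\qquad
\Bigl\|\sum_{s\in T}\rho(s)-\sum_{g\ne1}p_g\rho(g)\Bigr\|\le3\delta k.
\end{equation}

Let $m=\sum p_g$, so that $p(n-1)/2\le m\le p(n-1)$. The first inequality, applied to a constant
vector, gives $\bigl||T|-m\bigr|\le2\delta k$ and hence (i). On vectors with sum zero,
$\sum_{g\ne1}\lambda(g)$ acts as $-1$. Writing $p_g=p/2+(p_g-p/2)$, we see that on these vectors
the adjacency operator has all eigenvalues at most
\[
m-p(n-1)/2+2\delta k\le m/2+2\delta k\le\tfrac35|T|.
\]
Applying the Laplacian form to $\mathbf1_Z-\theta$ gives (ii).

For $x\in\Sym(G)$ let $f_x=n^{-1/2}\sum_ve_v\otimes e_{x(v)}$. This is a unit vector, and
$\langle\rho(g)f_x,f_x\rangle$ is the proportion of $v$ with $x(gv)\in\invp g\,x(v)$. Its average
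over $x\in H$ is $1-\kappa_H(g)$. So \eqref{eq:conc} and Lemma~\ref{lem:dense} give
\[
\sum_{s\in T}\kappa_H(s)\ge\sum_{g\ne1}p_g\kappa_H(g)-5\delta k
\ge\frac p2\cdot\frac n{600}\cdot\frac13-5\delta k\ge\eps k.\qedhere
\]
\end{proof}

From now on we work within the event of Lemma~\ref{lem:spectral} whenever we draw conclusions
about a near set. A group $H$ is \emph{extra for $T$} if
\[
R(G)\le H\le\Aut(\Cay(G,T))\qquad\text{and}\qquad H\not\le\Xi(G).
\]
We must show that it is likely that no near set has an extra group. The letter $X$ always denotes
the stabilizer of $1$ in $H$.

\section{Witnesses and normal subgroups with few orbits}\label{sec:witness}

\subsection{The probability of a fixed pattern}

\begin{definition}[Witness]
Let $L\le G$ and let $\Pi$ be a partition of $L\backslash G$. Two elements of $G$ are
\emph{$\Pi$-equivalent} if their cosets lie in the same part. The pair $(L,\Pi)$ is a
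\emph{witness} for a connection set $T$ if:
\begin{enumerate}[label=(W\arabic*),nosep,leftmargin=*]
\item whenever $T$ meets a coset, it meets every coset in the same part;
\item at least $\eps k$ elements $s\in T$ are $\Pi$-equivalent to an element of
$T\setminus\invp s$.
\end{enumerate}
\end{definition}

Suppose that $H$ is extra for a near $T$ and preserves the partition $L\backslash G$. Since $X$
preserves $T$, condition (W1) holds for every $\Pi$ that refines the orbits of $X$ on
$L\backslash G$. By Lemma~\ref{lem:spectral}(iii), \emph{the partition into these orbits is itself
a witness}.

A \emph{$5$-relation} on $L\backslash G$ is a reflexive symmetric relation in which each coset is
related to at most five cosets. Given one, call $s\in T$ \emph{matched in $T$} if $Ls$ is related
to $Ls'$ for some $s'\in T\setminus\invp s$.

\begin{lemma}[Few matches]\label{lem:match}
Fix a subgroup $L$ of index $u>\tau$ and a $5$-relation on $L\backslash G$. The probability that
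some near $T$ has at least $\eps k$ matched elements is at most $u^{-\eps k/30}$.
\end{lemma}

\begin{proof}
Let $T$ be such a set. Suppose that $s\in S\cap T$ is matched in $T$ but not in $S$. Then $Ls$ is
one of the at most $5\delta k$ cosets related to a coset that meets $T\setminus S$, and
$S\cap Ls\subseteq\invp s$. There are at most $10\delta k$ such $s$. So at least
$\eps k-11\delta k\ge\eps k/2$ elements are matched in $S$.

Join two distinct nonidentity inverse pairs if they contain elements in related cosets. This graph
has maximum degree at most $D=10|L|$. The subgraph induced by the selected pairs has at least
$\eps k/4$ nonisolated vertices. Put $j=\lceil\eps k/8\rceil$. A bipartition of a spanning forest
gives disjoint sets $A,B$ of selected pairs such that $|A|\le j=|B|$ and every member of $B$ has a
neighbor in $A$.

The sum over all $A$ of the probability that $A$ is selected is at most $(1+p)^n\le e^k$. For each
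$A$ there are at most $\binom{jD}j\le(eD)^j$ choices of $B$. Since $k\le u^{2/3}$, the probability
is at most
\[
e^k(eDp)^j=e^k(10ek/u)^j\le e^k(28u^{-1/3})^{\eps k/8}\le u^{-\eps k/30}.\qedhere
\]
\end{proof}

\begin{lemma}[A fixed witness is improbable]\label{lem:witness}
Fix $(L,\Pi)$. The probability that it is a witness for some near set is at most
\begin{enumerate}[label=(\roman*),nosep]
\item $u^{-\eps k/30}$, if $L$ has index $u>\tau$;
\item $p^{\eps k/200}$, if $L=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Order each part cyclically, and relate two of its cosets if their cyclic distance is at most
two. This is a $5$-relation. Let $s$ be as in (W2). If its part has at most five cosets, then $s$
is matched. Otherwise four other cosets are related to $Ls$. By (W1) all four meet $T$, and at
least three of them avoid $\invp s$. So $s$ is again matched, and Lemma~\ref{lem:match} applies.

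(ii) The partition $\Pi$ generates an equivalence relation on the nonidentity inverse pairs. Cut
each class of size at least two into \emph{pieces} of two or three pairs. If $(1,\Pi)$ is a witness
for $T$, then $T$ contains at least $\eps k/6$ pieces and splits none. If $T$ is also near, then
$S$ contains at least $\eps k/7$ pieces and splits at most $\delta k$.

A given piece is contained in $S$ with probability at most $p^2$. It is split with probability at
least $(p/2)(1-p)\ge p/8$. Give it the weight $z=1+1/(16p)$ in the first case, $1/2$ in the second,
and $1$ otherwise. The weights are independent, and each has mean at most $1$. Since
$z\ge p^{-1/16}$ and $p\le3/4$, Markov's inequality for their product bounds the probability by
$z^{-\eps k/7}2^{\delta k}\le p^{\eps k/200}$.
\end{proof}

A \emph{short list} is a family of pairs $(L,\Pi)$ that depends only on $G$ and $k$, in which every
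$L$ has index greater than $\tau$, and which has at most
\[
u^{O(\log n+k^{0.96})}
\]
members of each index $u$. We use three such lists. Summing Lemma~\ref{lem:witness}(i) over $u$,
with $C$ large, gives the following.

\begin{corollary}\label{cor:list}
For a given short list, it is likely that none of its members is a witness for a near set.
\end{corollary}

\subsection{Restricting an automorphism to a few cosets}

\begin{lemma}[A small set displays the changes]\label{lem:sample}
Let $H$ be extra for a near $T$, and let $L\le G$ have index $u\le\tau$. There are $x\in H$ and
$D\subseteq G$, with $|D|\le k^{4/5}$, such that the set $U=LD$ has the following property. For at
least $\eps k$ elements $s\in T$ there is $v\in U$ with $sv\in U$ and
$x(sv)x(v)^{-1}\in T\setminus\invp s$.
\end{lemma}

\begin{proof}
Let $D_1$ represent $\lceil\sqrt u\,\rceil$ distinct cosets of $L$. Let $D_2$ consist of
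$\lceil2\sqrt u\log(2u)\rceil$ independent uniform elements of $G$. A given coset misses
$LD_1D_2^{-1}$ with probability at most $(2u)^{-2}$. So we can choose $D_2$ with
$LD_1D_2^{-1}=G$. The set $D=D_1\cup D_2$ has size at most $k^{4/5}$, and $UU^{-1}=G$.

For each $s\in T$ fix $v_s\in U$ with $sv_s\in U$. For uniform $x\in H$, the label
$x(sv_s)x(v_s)^{-1}$ lies in $T$, and it lies outside $\invp s$ with probability $\kappa_H(s)$.
Lemma~\ref{lem:spectral}(iii) now supplies $x$.
\end{proof}

\begin{proposition}[Few orbits]\label{prop:few}
It is likely that no extra group for a near set has a normal subgroup $N\le\Xi(G)$ with at most
$\tau$ orbits.
\end{proposition}

\begin{proof}
Given such $H$, $T$ and $N$, apply Lemma~\ref{lem:sample} with $L=N(1)$. Let $\Pi$ be the partition
of $G$ generated by the relations
\begin{equation}\label{eq:relations}
wv^{-1}\sim x(w)x(v)^{-1}\qquad(v,w\in U).
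\end{equation}
It refines the orbits of $X$, so it satisfies (W1), and the lemma gives (W2). Thus $(1,\Pi)$ is a
witness.

The partition depends only on $U$ and $x|_U$. Since $x(\nu(d))=(x\nu x^{-1})(x(d))$ for $\nu\in N$,
these are determined by $N$, the automorphism of $N$ induced by $x$, the set $D$, and $x|_D$. As
$|\Xi(G)|\le8n$, there are at most
\[
\exp\bigl(O(\log^2n+k^{4/5}\log n)\bigr)
\]
possibilities for these data, and they can be listed without reference to $S$. Each gives a witness
with probability at most $p^{\eps k/200}$.

If $p\le n^{-1/2}$, this probability is at most $\exp(-\eps k\log n/400)$, and the union bound
succeeds because $k\ge C\log n$. If $p>n^{-1/2}$, then $k>\sqrt n$. The number of possibilities is
then $e^{o(k)}$, and the union bound succeeds because $p\le3/4$.
\end{proof}

\begin{remark}\label{rem:dense}
If $k\ge n^{2/3}$, the trivial subgroup has at most $\tau$ orbits. In this range, which includes
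the original Babai--Godsil conjecture, Theorem~\ref{thm:weighted} is already proved, without the
classification of finite simple groups.
\end{remark}

\section{Minimal extra groups and the abelian case}\label{sec:minimal}

\subsection{Passing to a quotient}

Let $T$ be near, and let $H$ be an extra group for $T$ of least order. Let $N$ be the largest
normal subgroup of $H$ contained in $\Xi(G)$, and put
\[
K=N(1),\qquad t=|G:K|,\qquad\oH=H/N.
\]
The likely events below do not depend on the choice of $T$ or $H$.

\begin{lemma}[The quotient action]\label{lem:quotient}
It is likely that the following hold for all such $T$ and $H$.
\begin{enumerate}[label=(\roman*),nosep]
\item $K$ is normal in $G$, and $t>\tau$.
\item If $N<M\trianglelefteq H$, then $H=R(G)M$, and $M$ has at most $\tau$ orbits.
\item $\oH$ acts faithfully on $Q=G/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bound on $t$ is Proposition~\ref{prop:few}. Given $l\in K$, choose $\nu\in N$ with
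$\nu(1)=l$. For $g\in G$, the point $\nu(g)$ lies in $Kg$ and equals $gl$ or $g^{-1}l$. So
$Kgl^{-1}$ is $Kg$ or $Kg^{-1}$. Hence
\[
KgK\subseteq Kg\cup Kg^{-1}\qquad\text{for all }g\in G.
\]
Suppose that $KgK\ne Kg$. Then $Kg^{-1}$ is the other coset in $KgK$, so $Kg^{-1}l^{-1}=Kg$ for
some $l\in K$. The displayed inclusion for $lg$ now gives $KgK\subseteq Kg$, a contradiction. Thus
$KgK=Kg$ for all $g$, and $K$ is normal.

(ii) By the choice of $N$ we have $M\not\le\Xi(G)$. So $R(G)M$ is extra, and equals $H$ by
minimality. Put $L=M(1)$. Since $M$ acts trivially on $L\backslash G$, the groups $H$ and $R(G)$
induce the same permutations of that set. The stabilizer of the point $L$ in $H$ is $XM$. Therefore
the orbits of $X$ on $L\backslash G$ are given by the double cosets $LgL$.

This witness depends only on $L$. By \ref{I:LPS}, the double coset partitions of the subgroups of
index greater than $\tau$ form a short list. Corollary~\ref{cor:list} gives $|G:L|\le\tau$.

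(iii) The kernel of $H$ on $Q$ contains $N$ and has $t>\tau$ orbits. By (ii) it equals $N$.
\end{proof}

We identify $Q$ with the image of $R(G)$ in $\oH$, which acts regularly on $Q$. The image of $X$ is
the full stabilizer of the point $K$, because $N$ is transitive on $K$. Choose a minimal normal
subgroup $\oM=M/N$ of $\oH$. Then $\oH=Q\oM$.

\subsection{Abelian minimal normal subgroups}

\begin{proposition}\label{prop:abelian}
It is likely that $\oM$ is nonabelian for all choices of $T$, $H$ and $\oM$.
\end{proposition}

The proof bounds $t$ by a power of $k$. After that, the action of $\oM$ on a few of its orbits is
cheap to describe.

\begin{proof}
Suppose that $\oM$ is an elementary abelian $q$-group. Put $L=M(1)$, which has index $u\le\tau$.
The group $W$ induced by $\oM$ on $L/K$ is abelian and transitive, hence regular. So $|L/K|=q^e$
for some $e$.

The centralizer of $\oM$ in $Q$ is normal in $\oH=Q\oM$. Its preimage in $H$ lies in
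$R(G)N\le\Xi(G)$, so this centralizer is trivial. Thus $Q$ acts faithfully and irreducibly on
$\oM$, and $O_q(Q)=1$. A Sylow $q$-subgroup of $Q$ has index at most $u$. By \ref{I:Zenkov},
\[
t\le u^3\le k^{9/2}.
\]

Apply Lemma~\ref{lem:sample} to $L$. Since $H=R(G)M$ and right translations preserve labels, we may
take $x\in M$. Let $\Pi$ be the partition of $Q$ generated by the relations \eqref{eq:relations},
read modulo $K$. It refines the orbits of $X$ on $Q$, so $(K,\Pi)$ is a witness. It depends only on
the action of $x$ on the cosets of $K$ contained in $U=LD$.

We count the possibilities for a given $t$. There are $t^{O(\log n)}$ choices of $K$ by
\ref{I:LPS}, and then $t^{O(\log t)}$ choices of $L$. The group $W$ is normalized by the right
translations of $L/K$. So it is the translation group of an affine structure on $L/K$ that these
right translations preserve. As they act regularly, this structure is determined by a homomorphism
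from $L/K$ to the affine group of $\F_q^e$. There are $t^{O(\log^2t)}$ such homomorphisms.

Finally, for $d\in D$ the action of $x$ on $Ld/K$ has the form $yd\mapsto w_d(y)d$ with $w_d\in W$.
The image of $D$ in $Q$ and the elements $w_d$ can be chosen in $t^{O(k^{4/5})}$ ways. Since
$\log t=O(\log k)$, the resulting pairs $(K,\Pi)$ form a short list. Apply
Corollary~\ref{cor:list}.
\end{proof}

\section{Nonabelian minimal normal subgroups}\label{sec:nonabelian}

We keep the notation of Section~\ref{sec:minimal}, and write
\[
\oM=\Lambda_1\times\dots\times\Lambda_\ell,\qquad\Lambda_i\cong\Lambda\text{ nonabelian simple}.
\]
For $v\in G$, let $Y_v$ be the stabilizer in $\oM$ of the coset $Kv$. Put $\mu=|T|\le2k$. The
quotient graph on $Q$ is connected and has valency at most $\mu$. So
\begin{equation}\label{eq:index}
|Y_v:Y_v\cap Y_w|\le\mu\qquad\text{whenever $v$ and $w$ are adjacent.}
\end{equation}
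Fixing the points of $Q$ one at a time, each adjacent to an earlier one, gives a chain of subgroups
from $Y_1$ to the identity with all indices at most $\mu$. The existence of such a chain passes to
subgroups and quotients. Hence
\begin{equation}\label{eq:section}
\text{every nontrivial section of $Y_1$ has a proper subgroup of index at most $\mu$.}
\end{equation}

\subsection{Adjacent stabilizers must differ}

Elements of $\Xi(G)$ can fix half of the vertices. The next lemma avoids them by considering only
elements of odd order.

\begin{lemma}[Fixed points]\label{lem:fixed}
It is likely that, for all $T$ and $H$, every nontrivial element of odd order in $\oH$ fixes at
most $t/10$ points of $Q$.
\end{lemma}

\begin{proof}
For a normal subgroup $K$ of index $t>\tau$ and cosets $Kg_1,Kg_2$, relate each coset $Kg$ to
itself and to the cosets $Kgg_i^{\pm1}$. There are $t^{O(\log n)}$ such $5$-relations for each $t$.
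By Lemma~\ref{lem:match}, it is likely that every near set has fewer than $\eps k$ matched elements
for each of them.

Let $x\in H$ induce a nontrivial permutation of odd order on $Q$. Let $Z\subseteq G$ be the union
of the cosets that it fixes, and write $|Z|=\theta n$. For $z\notin Z$, write $x(z)=g_1z$ and
$x^2(z)=g_2z$. The cosets $K,Kg_1,Kg_2$ are distinct.

Suppose that $s\in T$ and $sz\in Z$. Then $x^i(sz)$ is a neighbor of $g_iz$ lying in $Ksz$. So $T$
meets both $Ksg_1^{-1}$ and $Ksg_2^{-1}$. Neither coset contains $s$, and at most one contains
$s^{-1}$. Thus $s$ is matched. It follows that each $z\notin Z$ has fewer than $\eps k$ neighbors in
$Z$. Lemma~\ref{lem:spectral} gives
\[
\tfrac25\cdot\tfrac k3\,\theta(1-\theta)n\le\eps k(1-\theta)n.
\]
Since $\theta<1$, we obtain $\theta\le1/10$.
\end{proof}

\begin{corollary}\label{cor:differ}
For each $v\in G$, let $\mathcal J(v)$ be a set of $j$ subgroups of $Y_v$, none of them a
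$2$-group. Then $|\mathcal J(v)\setminus\mathcal J(w)|\ge j/3$ for some adjacent $v$ and $w$.
\end{corollary}

\begin{proof}
For a subgroup $P$, let $Z_P=\{v:P\in\mathcal J(v)\}$. Lemma~\ref{lem:fixed} gives
$|Z_P|\le n/10$. By Lemma~\ref{lem:spectral}(ii), at least $\mu|Z_P|/3$ edges leave $Z_P$. Summing
over $P$, the total of $|\mathcal J(v)\setminus\mathcal J(w)|$ over the $\mu n$ ordered adjacent
pairs is at least $\mu nj/3$.
\end{proof}

\subsection{Two facts about subgroups}

\begin{lemma}[Products of perfect groups]\label{lem:perfect}
A subgroup of index at most $\mu$ in a direct product of perfect groups contains all but at most
$2\log_2\mu$ of the factors.
\end{lemma}

\begin{proof}
Consider the action on the cosets of the subgroup. Choose a minimal set of factors whose product is
transitive. Adjoining these factors one at a time at least doubles the orbit length at each step,
so there are at most $\log_2\mu$ of them.

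The remaining factors commute with a transitive group. They therefore induce a semiregular group,
of order at most $\mu$. A nontrivial perfect group is not contained in a group that it centralizes.
So each remaining factor that acts nontrivially at least doubles the order of the induced group,
and there are at most $\log_2\mu$ of these. All other factors act trivially and lie in the
subgroup.
\end{proof}

We use the standard fact that the $3$-cycles of a permutation group generate a direct product of
groups $\Alt(B)$, for disjoint sets $B$ of size at least three. We call these sets its
\emph{cells}.

\begin{lemma}[Large subgroups of simple groups]\label{lem:large}
There is an absolute constant $c_0>0$ with the following property. Let $\Lambda$ be nonabelian
simple, and let $J\le\Lambda$ have order greater than $|\Lambda|^{1-c_0}$. Then $J$ is not
solvable. Moreover:
\begin{enumerate}[label=(\roman*),nosep]
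\item if $\Lambda=\Alt(a)$, then $J$ has a cell of size at least $\sqrt a$;
\item if $\Lambda$ is of Lie type, then $J$ has a nonabelian composition factor all of whose proper
subgroups have index at least $\exp(c_0(\log|\Lambda|)^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{I:simple}, if a simple group $\Lambda_0$ of Lie type has a proper subgroup of index $m$,
then
\begin{equation}\label{eq:lie}
\log|\Lambda_0|=O(\log^2m).
\end{equation}
Take $c_0<1/10$. For groups of bounded order, and for groups of Lie type of bounded rank, a small
enough $c_0$ forces $J=\Lambda$, and the conclusions hold. It remains to treat alternating groups of
large degree and classical groups of large dimension.

\emph{Alternating groups.} We recall Bochert's argument that a group of degree $m$ without
$3$-cycles has a base of size at most $m/2$. If a smallest base $\Sigma$ is larger, its complement
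is not a base, so some $g\ne1$ has support inside $\Sigma$. Let $g$ move $\sigma$. Some $h\ne1$
fixes $\Sigma\setminus\{\sigma\}$ pointwise, and $h$ must move $\sigma$. The two supports meet in
exactly one point, so $[g,h]$ is a $3$-cycle.

Now suppose that all cells of $J$ have size less than $\sqrt a$, and that together they cover $b$
points. The kernel of the action on the set of cells has index at most $a^{b/3}$. It induces a group
of order at most $a^{b/2}$ on the $b$ points. The pointwise stabilizer of these points has no
$3$-cycle, so its order is at most $a^{(a-b)/2}$. Thus $|J|\le a^{5a/6}<|\Lambda|^{9/10}$, a
contradiction. This proves (i), and $J$ is not solvable because $\sqrt a\ge5$.

\emph{Classical groups.} Let the natural module have large dimension $d$ over $\F_q$ or
$\F_{q^2}$, of characteristic $r$. The order formulas give $|\Lambda|\ge q^{d^2/3}$, and show that a
Sylow $r$-subgroup has order at most $|\Lambda|^{1/2}$. Let $\widehat J$ be the preimage of $J$ in
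the quasisimple linear group. The quotient $\widehat J/O_r(\widehat J)$ acts faithfully and
completely reducibly on the sum of the composition factors of the module. Apply \ref{I:Collins} to
this quotient. The abelian normal subgroups $A$ and $Z(E)$ have order prime to $r$, hence at most
$q^{2d}$. Therefore
\[
|E/Z(E)|\ge\frac{|\Lambda|^{9/10}}{|\Lambda|^{1/2}\,q^{4d}\,d^{O(d)}}\ge|\Lambda|^{1/3}.
\]
An absolutely irreducible constituent on which $j$ components of $E$ act nontrivially has dimension
at least $2^j$. So $E$ has at most $d$ components. One of them gives a composition factor
$\Lambda_0$ of $J$, of Lie type, with
\[
\log|\Lambda_0|\ge\frac{\log|\Lambda|}{3d}=\Omega\bigl((\log|\Lambda|)^{1/2}\bigr).
\]
Now \eqref{eq:lie} gives (ii), after decreasing $c_0$ if necessary.
\end{proof}

\subsection{The order of the minimal normal subgroup}

\begin{proposition}\label{prop:order}
In the likely events established above, $|\oM|\le t^{4/c_0}\exp(k^{0.96})$.
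\end{proposition}

The proof compares $Y_1$ with the coordinates of $\oM$. Most coordinates contribute a fixed power
of $|\Lambda|$ to the index of $Y_1$. Expansion shows that only $O(\log k)$ coordinates fail to do
so, and handles the remaining case of few coordinates.

\begin{proof}
\emph{Good and bad coordinates.} Let $\pi_i$ be the projection onto $\Lambda_i$, and put
\[
A_i=\pi_i\bigl(Y_1\cap(\Lambda_i\times\dots\times\Lambda_\ell)\bigr),\qquad
B_i=\pi_i\bigl(Y_1\cap(\Lambda_1\times\dots\times\Lambda_i)\bigr),\qquad J_i=A_i\cap B_i.
\]
Then $|Y_1|=\prod|A_i|=\prod|B_i|$ and $|A_i||B_i|\le|\Lambda||J_i|$. The commutator of an element
of $\Lambda_i\times\dots\times\Lambda_\ell$ with an element of
$\Lambda_1\times\dots\times\Lambda_i$ lies in $\Lambda_i$. Hence
\begin{equation}\label{eq:derived}
[J_i,J_i]\le Y_1\cap\Lambda_i.
\end{equation}
Call $i$ \emph{bad} if $|J_i|>|\Lambda|^{1-c_0}$, and let $b$ be the number of bad indices. We have
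$|Y_1|^2\le|\Lambda|^{2\ell-c_0(\ell-b)}$, so
\[
t\ge|\oM:Y_1|\ge|\Lambda|^{c_0(\ell-b)/2}.
\]
If $b\le\ell/2$, this gives $|\oM|\le t^{4/c_0}$. Assume from now on that $b>\ell/2$.

\emph{There are few bad coordinates.} Let $D_i(v)$ be the largest perfect subgroup of
$Y_v\cap\Lambda_i$. Let $\mathcal J(v)$ be the set of those $D_i(v)$ that are nontrivial. Its size
$j$ is independent of $v$, because $\oH$ is transitive and permutes the factors. By
Lemma~\ref{lem:large} and \eqref{eq:derived}, we have $j\ge b$.

Let $v$ and $w$ be adjacent. By \eqref{eq:index} and Lemma~\ref{lem:perfect}, all but
$4\log_2\mu$ indices $i$ satisfy both $D_i(v)\le Y_w$ and $D_i(w)\le Y_v$. For these indices
$D_i(v)=D_i(w)$. Corollary~\ref{cor:differ} gives $j\le12\log_2\mu$, and hence
\[
\ell\le24\log_2\mu.
\]
If $\log|\Lambda|\le k^{0.95}$, it follows that $|\oM|\le\exp(k^{0.96})$. We finish by showing that
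$\log|\Lambda|>k^{0.95}$ is impossible. In that case $\Lambda$ is alternating or of Lie type. Fix a
bad index $i$.

\emph{Lie type.} The group $J_i$ is a section of $Y_1$. By Lemma~\ref{lem:large}(ii), it has a
composition factor all of whose proper subgroups have index at least
$\exp(c_0k^{0.95/4})>2k$. This contradicts \eqref{eq:section}.

\emph{Alternating type.} Let $\Lambda=\Alt(a)$. Then $a\ge k^{0.9}$, so $\mu\le a^{1.2}$ and
$\ell=O(\log a)$. Now let $\mathcal J(v)$ be the set of subgroups of $Y_v$ generated by a $3$-cycle
of one of the factors. Its size $j$ is again independent of $v$. By Lemma~\ref{lem:large}(i) and
\eqref{eq:derived}, the group $Y_1\cap\Lambda_i$ has a cell of size at least $\sqrt a$. So
$j\ge a^{3/2}/8$.

Let $v$ and $w$ be adjacent, and consider the cells of the $\ell$ groups $Y_v\cap\Lambda_h$. The
cells of size less than $a^{0.1}$ account for at most $\ell a^{1.2}$ members of $\mathcal J(v)$. For
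any other cell $B$, the subgroup $Y_w\cap\Alt(B)$ has index at most
\[
\mu\le|B|^{12}<\binom{|B|}{13}
\]
in $\Alt(B)$. By \ref{I:DM}, it contains all but a proportion $36/|B|$ of the $3$-cycles of $B$.
Therefore
\[
|\mathcal J(v)\setminus\mathcal J(w)|\le\ell a^{1.2}+36a^{-0.1}j<j/3.
\]
This holds for every adjacent pair, contradicting Corollary~\ref{cor:differ}.
\end{proof}

\subsection{Counting the actions}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Work in the intersection of the likely events of Lemmas~\ref{lem:spectral}, \ref{lem:quotient}
and~\ref{lem:fixed} and Proposition~\ref{prop:abelian}. Every near set generates $G$. Suppose that
some near $T$ does not realize $\Xi(G)$. Then $T$ has an extra group, and we choose $H$, $K$, $Q$
and $\oM$ as above. The group $\oM=\Lambda^\ell$ is nonabelian, and its order is at most
\[
h=t^{4/c_0}\exp(k^{0.96}).
\]
Let $\Pi$ be the partition of $Q$ into orbits of $X$. Then $(K,\Pi)$ is a witness for $T$. We show
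that these witnesses belong to a short list.

Fix $t$. There are $t^{O(\log n)}$ choices of $K$. Since $\oH=Q\oM$, the group $Q$ permutes the
factors of $\oM$ transitively. So the semidirect product $\oM\rtimes Q$, with its distinguished
subgroup $Q$, is determined up to isomorphism by three data: the group $\Lambda$, the stabilizer
$Q_1\le Q$ of one factor, and a homomorphism $Q_1\to\Aut\Lambda$. By \ref{I:simple}, and because
$Q_1$ is generated by at most $\log_2t$ elements, there are at most
\[
O(h)\cdot t^{O(\log t)}\cdot h^{2\log_2t}
\]
choices for these data.

The semidirect product maps onto $\oH$, and so it acts on $Q$, extending the regular action. This
action, and with it $\Pi$, is determined by the stabilizer of the identity of $Q$. That stabilizer
has index $t$ in a group of order at most $ht$. By \ref{I:LPS}, it can be chosen in
$t^{O(\log(ht))}$ ways.

The total is $t^{O(\log n+\log h)}=t^{O(\log n+k^{0.96})}$, so the list is short. By
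Corollary~\ref{cor:list}, it is likely that none of its members is a witness for a near set. We
have used boundedly many likely events, and on their intersection every near set realizes $\Xi(G)$.
\end{proof}

\section{Finite prescriptions, isomorphisms and further questions}\label{sec:cons}

Because Theorem~\ref{thm:weighted} allows arbitrary edits, it gives a finite counterpart of the
prescription theorem of \cite{Sut}, with control of the valency.

\begin{corollary}[Sparse realizations with prescribed data]
There is an absolute constant $c>0$ with the following property. Let $|G|=n\ge2$, and let $A$ and
$B$ be disjoint connection sets with $|A\cup B|+\log n\le cn$. Then $\Xi(G)$ is realized by a
connection set $T$ with
\[
A\subseteq T,\qquad T\cap B=\varnothing,\qquad|T|=O(|A\cup B|+\log n),
\]
whose Cayley graph has normalized second eigenvalue at most $3/5$.
\end{corollary}

\begin{proof}
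Take $k=\max\{C\log n,\ |A\cup B|/\delta\}$ and $p=k/n$, which is at most $1/2$ for small $c$. For
$p$-random $S$, the set $T=(S\cup A)\setminus B$ is near. Apply Theorem~\ref{thm:weighted} together
with Lemma~\ref{lem:spectral} and the eigenvalue bound in its proof.
\end{proof}

The next consequence uses the standard argument of Babai \cite{Bab}.

\begin{corollary}[The graph determines the group]
In the setting of Theorem~\ref{thm:A}, the following holds with probability at least $1-e^{-ck}$.
Every isomorphism from the random graph to a Cayley graph of any group $G'$ is a group isomorphism
$G\to G'$ followed by a right translation.
\end{corollary}

\begin{proof}
Suppose that the graph is a GRR, and translate the isomorphism $f$ so that $f(1)=1$. Then
$f^{-1}R(G')f$ is a regular group of automorphisms, so it equals $R(G)$. Comparing the elements that
send $1$ to $g$ gives $f(vg)=f(v)f(g)$.
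\end{proof}

Three questions remain. The first is whether $(1+o(1))\log_2n$ random elements suffice in
Theorem~\ref{thm:A}; our constant is far larger. The second is whether the threshold for each group
is controlled by the number of random elements needed to generate it. Our proof needs $\log n$
elements both for operator concentration and for the union bound over subgroups, so this would
require new ideas. The third is whether the logarithmic threshold can be proved without the
classification of finite simple groups.

\end{document}
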